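\documentclass{article}

\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Deg}{\operatorname{Deg}}
\newcommand{\D}{\Deg_{\max}}
\newcommand{\Qmin}{Q_{\min}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Riesz transforms on graphs with non-negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on a weighted graph with non-negative Bakry--\'Emery curvature the Riesz transform is bounded on $\ell^p$ for $2\le p<\infty$, with norm at most $126(p-1)$. The bound does not depend on the degree, the weights or the size of the graph, and the adjoint transform is of weak type $(1,1)$ with an absolute constant. This extends Bakry's theorem from diffusions to reversible Markov chains, in the full range of exponents where a dimension-free extension is possible. We obtain analogous estimates under non-negative Ollivier curvature, at any scale. The proofs do not use volume doubling.
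\end{abstract}

\section{Introduction}

The gradient of a function and the square root of its Laplacian have the same $L^2$ norm. Whether their $L^p$ norms are comparable is the problem of the boundedness of the Riesz transform. The comparison holds with constants independent of the dimension in Euclidean space~\cite{Stein83} and in Gauss space~\cite{Meyer}. Meyer's problem is to decide for which symmetric Markov semigroups it holds; see~\cite{JMP} for an account. For diffusions, and in particular for Riemannian manifolds, Bakry showed that non-negative curvature is sufficient~\cite{Bakry85,Bakry87}. His argument relies on the chain rule, which fails for processes with jumps.

On graphs there are three kinds of results. Lust-Piquard proved dimension-free bounds for $p\ge2$ on the hypercube and on products of abelian groups~\cite{LP98,LP04}, and Junge, Mei and Parcet extended them to Fourier multipliers~\cite{JMP}. These proofs use the group structure. Second, under the Bakry--\'Emery condition alone, Junge and Mei proved $\|\sqrt{-\Delta}f\|_p\le C_p\|\sqrt{\Gamma f}\|_p$ for $p\geq 2$~\cite{JM}. This is the inequality opposite to the boundedness of the Riesz transform. Third, Calder\'on--Zygmund theory applies when volume doubling and heat kernel bounds are available~\cite{CD,ACDH,Russ,BadrRuss}. Guo, Huang and Huang recently derived doubling and Poincar\'e inequalities from non-negative Bakry--\'Emery curvature~\cite{GHH}, but constants obtained in this way depend on the degree. Under non-negative Ollivier curvature, the published results give polynomial growth~\cite{Poly}, and doubling for graphs with finitely many triangles~\cite{Triangles}. To our knowledge it has remained open whether either curvature condition implies a bound on the Riesz transform for $p>2$ that is independent of the degree.

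In this paper we show that both do. For Bakry--\'Emery curvature the constant depends on $p$ alone, and its linear growth in $p$ is optimal. For Ollivier curvature the same is true on simple graphs, with the gradient measured edge by edge. In both cases we also get an endpoint estimate of weak type.

In Section~\ref{sec:idea} we describe the decomposition on which everything rests. Sections~\ref{sec:BE} and~\ref{sec:Oll} state the results for the two curvature notions, and Section~\ref{sec:examples} gives examples and discusses sharpness. The proofs are collected in Section~\ref{sec:proofs}.

\subsection{Notation}

Let $G=(V,w,m)$ be a connected, locally finite graph with symmetric edge weights $w$ and a positive vertex measure $m$. It is \emph{simple} if $m\equiv1$ and all edges have weight one. We write $d$ for the combinatorial distance, $B_r(x)$ for closed balls, and
\[
Q(x,y)=\frac{w(x,y)}{m(x)},\qquad \D=\sup_x\sum_yQ(x,y),\qquad \Qmin=\inf_{x\sim y}Q(x,y).
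\]
We always assume $\D<\infty$. This includes every irreducible reversible Markov chain on a finite set. The Laplacian and the carr\'e du champ are
\[
\Delta f(x)=\sum_yQ(x,y)(f(y)-f(x)),\qquad
\Gamma(f,h)(x)=\frac12\sum_yQ(x,y)(f(y)-f(x))(h(y)-h(x)),
\]
and $\Gamma f=\Gamma(f,f)$. Norms and inner products of functions refer to $m$. The operator $\Delta$ is bounded on every $\ell^p$, and $P_t=e^{t\Delta}$ is a symmetric Markov semigroup with $P_t1=1$. For $\delta\ge0$ we have
\begin{equation}\label{eq:root}
\sqrt{\delta-\Delta}\,f=\frac1{2\sqrt\pi}\int_0^\infty\bigl(f-e^{-\delta t}P_tf\bigr)\,t^{-3/2}\,dt .
\end{equation}

A \emph{vector field} is a real function $\omega$ on ordered pairs of adjacent vertices. An example is $\nabla f(x,y)=f(y)-f(x)$. We put $|\omega|(x)^2=\frac12\sum_yQ(x,y)\omega(x,y)^2$, so that $|\nabla f|=\sqrt{\Gamma f}$, and use the two norms
\[
\|\omega\|_p^p=\sum_xm(x)\,|\omega|(x)^p,\qquad
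\|\omega\|_{p,E}^p=\frac12\sum_{x,y}w(x,y)\,|\omega(x,y)|^p .
\]
For $p=2$ both come from the inner product $\ip\omega\eta=\frac12\sum_{x,y}w(x,y)\omega(x,y)\eta(x,y)$. The adjoint $\nabla^*$ of the gradient satisfies $\nabla^*\nabla=-\Delta$.

\subsection{The decomposition}\label{sec:idea}

To have an invertible operator, fix $\delta>0$ and let $L=\delta-\Delta$. None of our bounds will depend on $\delta$. The adjoint of the Riesz transform $\nabla L^{-1/2}$ sends a vector field $\omega$ to
\[
g=L^{-1/2}\nabla^*\omega .
\]
We want to bound the level sets of $g$ by the $\ell^1$ norm of $\omega$. To this end we minimize
\begin{equation}\label{eq:J}
J(\phi)=\tfrac12\ip{\phi}{\sqrt L\phi}-\ip g\phi
\end{equation}
among the functions whose gradient is everywhere at most $\lambda$, and write $g=\sqrt L\phi+u$ for the minimizer $\phi$. Non-negative curvature says that the heat semigroup preserves the constraint. As a consequence, $\sqrt L\phi$ is small in $\ell^2$ and the constraint is active only on a small set.

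Under Ollivier curvature the remainder $u$ vanishes outside this set, which finishes the argument. Under Bakry--\'Emery curvature $u$ spills over to the neighbors of the set, whose measure we cannot control. The main step of the paper is a bound on the $\ell^1$ norm of this overflow, in which curvature is used a second time (Lemmas~\ref{lem:escape} and~\ref{lem:overflow}).

The idea of replacing the Calder\'on--Zygmund decomposition by an obstacle problem for the square root of the Laplacian is due to Ouyang, Spector and Stockdale~\cite{OSS}. They constrain the size of a function in order to estimate the Riesz transform of $\R^n$, whereas we constrain a gradient in order to estimate the adjoint. Extracting regularity for a variational inequality from the invariance of its convex set goes back to Brezis and Stampacchia~\cite{BS}.

\subsection{Bakry--\'Emery curvature}\label{sec:BE}

\begin{definition}
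The graph $G$ satisfies $CD(0,\infty)$, or has \emph{non-negative Bakry--\'Emery curvature}, if for all $f:V\to\R$
\[
\Gamma_2f:=\tfrac12\Delta\Gamma f-\Gamma(f,\Delta f)\ge0 .
\]
\end{definition}

The following is our main result.

\begin{theorem}\label{thm:BE}
Suppose $G$ satisfies $CD(0,\infty)$, and let $f$ be finitely supported.
\begin{enumerate}[(i)]
\item For $2\le p<\infty$,
\[
\|\sqrt{\Gamma f}\|_p\le126\,(p-1)\,\|\sqrt{-\Delta}f\|_p .
\]
\item For $1<p\le2$,
\[
\|\sqrt{-\Delta}f\|_p\le\frac{126}{p-1}\,\|\sqrt{\Gamma f}\|_p .
\]
\item For $\tau>0$,
\[
m\{|\sqrt{-\Delta}f|>\tau\}\le\frac{42}\tau\,\|\sqrt{\Gamma f}\|_1 .
\]
\end{enumerate}
\end{theorem}

Together with the inequality of Junge and Mei, part (i) shows that for $2\le p<\infty$ the norms $\|\sqrt{\Gamma f}\|_p$ and $\|\sqrt{-\Delta}f\|_p$ are equivalent, uniformly over all finite reversible chains satisfying $CD(0,\infty)$. All three parts follow from one estimate for the adjoint transform.

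\begin{theorem}\label{thm:BEweak}
Suppose $G$ satisfies $CD(0,\infty)$. For all $\delta,\tau>0$ and every finitely supported vector field $\omega$,
\[
m\{|(\delta-\Delta)^{-1/2}\nabla^*\omega|>\tau\}\le\frac{42}\tau\,\|\omega\|_1 .
\]
\end{theorem}

\subsection{Ollivier curvature}\label{sec:Oll}

For $R\in\N$ we use the $R$-gradient of Kempton, Lippner and M\"unch~\cite{KLM},
\[
|\nabla_Rf|(x)=\max_{y\in B_R(x)}|f(y)-f(x)| .
\]

\begin{definition}\label{def:Oll}
The graph $G$ has \emph{non-negative Ollivier curvature at scale $R$} if $\Delta f(y)\le\Delta f(x)$ whenever $\|\nabla_Rf\|_\infty\le1$, $d(x,y)\le R$ and $f(y)-f(x)=1$.
\end{definition}

For $R=1$ this is non-negative curvature in the sense of Ollivier~\cite{Ollivier} and Lin, Lu and Yau~\cite{LLY}, in the form given by M\"unch and Wojciechowski~\cite{MW}. For every $R$ it follows from the condition $K_R\ge0$ of~\cite{KLM}, because a function as in the definition has $\Delta|\nabla_Rf|(x)\le0$. In particular it holds for the hexagonal lattice with $R=2$.

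When $\Qmin>0$ we set
\[
M=2R^2\,\D^{R-1}\,\Qmin^{-R}.
\]

\begin{theorem}\label{thm:Oll}
Suppose $\Qmin>0$ and $G$ has non-negative Ollivier curvature at scale $R$. Let $f$ be finitely supported.
\begin{enumerate}[(i)]
\item For $2\le p<\infty$,
\[
\|\nabla f\|_{p,E}\le6\,(p-1)\,M^{\frac12-\frac1p}\,\|\sqrt{-\Delta}f\|_p .
\]
\item For $1<p\le2$,
\[
\|\sqrt{-\Delta}f\|_p\le\frac6{p-1}\,M^{\frac1p-\frac12}\,\|\nabla f\|_{p,E}.
\]
\item For $\tau>0$,
\[
m\{|\sqrt{-\Delta}f|>\tau\}\le\frac{2\sqrt M}\tau\,\|\nabla f\|_{1,E}.
\]
\end{enumerate}
\end{theorem}

For a simple graph and $R=1$ we have $M=2$, whatever the degree. H\"older's inequality gives $\|\sqrt{\Gamma f}\|_p\le\D^{1/2-1/p}\|\nabla f\|_{p,E}$ for $p\ge2$. So part (i) also bounds $\|\sqrt{\Gamma f}\|_p$, with an additional factor. We do not know whether that factor is necessary. The underlying estimate is the following.

\begin{theorem}\label{thm:Ollweak}
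Under the assumptions of Theorem~\ref{thm:Oll}, for all $\delta,\tau>0$ and every finitely supported vector field $\omega$,
\[
m\{|(\delta-\Delta)^{-1/2}\nabla^*\omega|>\tau\}\le\frac{2\sqrt M}\tau\,\|\omega\|_{1,E}.
\]
\end{theorem}

\subsection{Examples and sharpness}\label{sec:examples}

Let $\mu$ be a finitely supported symmetric measure generating a group, and suppose $\mu$ is invariant under conjugation. Consider the Cayley graph with $w(x,xs)=\mu(s)$ and $m\equiv1$. The differences $D_sf(x)=f(sx)-f(x)$ commute with $\Delta$, and $\Gamma f=\frac12\sum_s\mu(s)(D_sf)^2$. Hence $\Gamma_2f=\frac12\sum_s\mu(s)\Gamma(D_sf)\ge0$, as is well known (compare~\cite{KKRT}).

\begin{corollary}
The estimates of Theorem~\ref{thm:BE} hold for all such Cayley graphs. In particular they hold for the hypercubes, for all abelian Cayley graphs, and for the symmetric groups generated by all transpositions.
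\end{corollary}

\begin{remark}
The numerical constants are not optimal, but the form of Theorem~\ref{thm:BE} is.
\begin{enumerate}[(a)]
\item On $\Z$ the Riesz transform is, up to sign, the discrete Hilbert transform with kernel $1/(\pi(n+\frac12))$. Its norm on $\ell^p$ has order $p$ as $p\to\infty$, and it is unbounded on $\ell^1$. Thus the order in $p$ cannot be improved, and (iii) cannot be replaced by an $\ell^1$ bound.
\item Part (i) has no dimension-free version for $p<2$, as Lamberton observed (see~\cite{LP98}). Indeed, let $f$ be the indicator of a vertex of the $n$-cube. Then $\|\sqrt{\Gamma f}\|_p\ge n^{1/p}/\sqrt2$, while $\|\sqrt{-\Delta}f\|_p=O(\sqrt n)$ by~\eqref{eq:root}.
\item Curvature cannot be dropped. The Riesz transform of two copies of $\Z^2$ joined by an edge is unbounded for $p>2$~\cite{Russ}.
\end{enumerate}
\end{remark}

\section{Proofs}\label{sec:proofs}

Until Section~\ref{sec:interpolation} we fix $\delta>0$ and a finitely supported vector field $\omega$, and write $L=\delta-\Delta$ and $g=L^{-1/2}\nabla^*\omega\in\ell^2$. We will use that for $h\in\ell^2$
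\begin{equation}\label{eq:energy}
\|\Gamma h\|_1=\|\nabla h\|_2^2=\ip h{-\Delta h}\le\|\sqrt Lh\|_2^2 .
\end{equation}

\subsection{The variational problem}

\begin{lemma}\label{lem:decomposition}
Let $\cC\subset\ell^2$ be closed and convex, with $0\in\cC$ and $P_t\cC\subset\cC$ for all $t\ge0$. Then $e^{-s\sqrt L}\cC\subset\cC$ for all $s\ge0$. Moreover, there is a decomposition $g=\sqrt L\phi+u$ with $\phi\in\cC$ such that
\begin{equation}\label{eq:VI}
\ip u{\psi-\phi}\le0\qquad\text{for all }\psi\in\cC .
\end{equation}
The numbers $X=\ip u{\sqrt L\phi}$ and $Y=\|\sqrt L\phi\|_2^2$ are non-negative and satisfy
\begin{equation}\label{eq:XY}
X+Y=\ip\omega{\nabla\phi}.
\end{equation}
\end{lemma}

\begin{proof}
By subordination, $e^{-s\sqrt L}$ is an average of the operators $e^{-\delta t}P_t$ with respect to a probability measure in $t$. Each of these preserves $\cC$, and so does the average.

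Since $\sqrt L$ is bounded and $\sqrt L\ge\sqrt\delta$, the functional $J$ of~\eqref{eq:J} has a minimizer $\phi$ on $\cC$. Put $u=g-\sqrt L\phi$. Differentiating $J$ at $\phi$ along the segment to $\psi$ gives~\eqref{eq:VI}. Taking $\psi=e^{-s\sqrt L}\phi$, dividing by $s$ and letting $s\to0$ gives $X\ge0$. Finally,
\[
X+Y=\ip g{\sqrt L\phi}=\ip{\nabla^*\omega}\phi=\ip\omega{\nabla\phi}.\qedhere
\]
\end{proof}

\subsection{Bakry--\'Emery curvature}

Throughout this section $G$ satisfies $CD(0,\infty)$. We begin with the standard gradient estimate and reverse Poincar\'e inequality.

\begin{lemma}\label{lem:gradient}
For $f\in\ell^2\cup\ell^\infty$ we have $\Gamma(P_tf)\le P_t\Gamma f$. For $f\in\ell^\infty$ we have $2t\,\Gamma(P_tf)\le P_t(f^2)$.
\end{lemma}

\begin{proof}
The operator $\Delta$ is bounded on every $\ell^p$, and $\Gamma$ is a bounded bilinear map $\ell^2\times\ell^2\to\ell^1$ and $\ell^\infty\times\ell^\infty\to\ell^\infty$. So we may differentiate:
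\[
\partial_sP_s\Gamma(P_{t-s}f)=2P_s\Gamma_2(P_{t-s}f)\ge0 .
\]
This gives the first claim. It also gives
\[
\partial_sP_s\bigl((P_{t-s}f)^2\bigr)=2P_s\Gamma(P_{t-s}f)\ge2\Gamma(P_tf),
\]
and the second claim follows by integrating over $[0,t]$.
\end{proof}

We also need Stein's maximal inequality for symmetric Markov semigroups,
\begin{equation}\label{eq:maximal}
\Bigl\|\sup_{t\ge0}|P_tF|\Bigr\|_2\le2\|F\|_2\qquad(F\in\ell^2).
\end{equation}
The constant $2$ comes from Rota's theorem and Doob's inequality; see~\cite[Chapters III and IV]{Stein70}.

Let
\[
\cC=\{\psi\in\ell^2:\Gamma\psi\le1\text{ everywhere}\}.
\]
This set is closed and convex, and Lemma~\ref{lem:gradient} shows that $P_t$ preserves it. Let $\phi,u,X,Y$ be given by Lemma~\ref{lem:decomposition}. By~\eqref{eq:XY} and the Cauchy--Schwarz inequality at each vertex,
\begin{equation}\label{eq:XYBE}
X+Y\le\|\omega\|_1 .
\end{equation}
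Put $F=\Gamma\phi$ and
\[
A=\{y\in V:P_tF(y)\le\tfrac12\text{ for all }t\ge0\},\qquad j(x)=\sum_{y\in A}Q(x,y).
\]
Since $0\le F\le1$, inequalities~\eqref{eq:maximal} and~\eqref{eq:energy} give
\begin{equation}\label{eq:bad}
m(V\setminus A)\le16\|F\|_2^2\le16\|F\|_1\le16Y .
\end{equation}

Consider a vertex where the constraint is active. The next lemma shows that if the walk jumps from there into $A$ at rate $j$, then the flow $e^{-s\sqrt L}$ relaxes the constraint at a rate of order at least $\sqrt j$.

\begin{lemma}\label{lem:escape}
If $F(x)=1$, then
\[
2\Gamma(\phi,\sqrt L\phi)(x)\ge\frac{\sqrt{j(x)}}{8\sqrt\pi}.
\]
\end{lemma}

\begin{proof}
Let $H=1-F$, so that $0\le H\le1$. For any two functions, $2\Gamma(a,a-c)=\Gamma a-\Gamma c+\Gamma(a-c)\ge\Gamma a-\Gamma c$. Hence Lemma~\ref{lem:gradient} yields
\[
2\Gamma(\phi,\phi-e^{-\delta t}P_t\phi)(x)\ge F(x)-P_tF(x)=P_tH(x).
\]
The map $h\mapsto\Gamma(\phi,h)(x)$ is a bounded linear functional on $\ell^2$, so~\eqref{eq:root} gives
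\begin{equation}\label{eq:escape}
2\Gamma(\phi,\sqrt L\phi)(x)\ge\frac1{2\sqrt\pi}\int_0^\infty P_tH(x)\,t^{-3/2}\,dt .
\end{equation}
The integrand is non-negative, so we may assume $j:=j(x)>0$.

We claim that $P_tH(x)\ge\frac18$ for all $t\ge1/j$. Suppose this fails for some such $t$. Every $y\in A$ has $P_tH(y)\ge\frac12$, and therefore $P_tH(y)-P_tH(x)\ge\frac38$. The second part of Lemma~\ref{lem:gradient} now gives
\[
\frac9{64}\le tj\Bigl(\frac38\Bigr)^2\le2t\,\Gamma(P_tH)(x)\le P_t(H^2)(x)\le P_tH(x)<\frac18,
\]
a contradiction. So the integral in~\eqref{eq:escape} is at least $\frac18\int_{1/j}^\infty t^{-3/2}\,dt=\sqrt j/4$.
\end{proof}

The room gained in Lemma~\ref{lem:escape} is enough to absorb an arbitrary small perturbation supported in $A$. By duality this controls $u$ on $A$.

\begin{lemma}\label{lem:overflow}
We have $\sum_{y\in A}m(y)|u(y)|\le21X$.
\end{lemma}

\begin{proof}
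Let $b$ be finitely supported in $A$, with $|b|\le\frac1{21}$, and set
\[
\psi_s=e^{-s\sqrt L}\phi+sb .
\]
We show that $\psi_s\in\cC$ for all sufficiently small $s>0$. Let $Z$ consist of the support of $b$ and its neighbors. Outside $Z$ we have $\Gamma\psi_s=\Gamma(e^{-s\sqrt L}\phi)\le1$ by Lemma~\ref{lem:decomposition}. Since $Z$ is finite, it remains to treat each $x\in Z$ separately.

If $F(x)<1$, then $\Gamma\psi_s(x)<1$ for small $s$ by continuity. Suppose $F(x)=1$. Then $x\notin A$, and so $b(x)=0$. Thus $x$ has a neighbor in the support of $b$, which shows $j(x)>0$. Moreover $\Gamma b(x)\le j(x)/(2\cdot21^2)$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:escape},
\[
\partial_s\Gamma\psi_s(x)\big|_{s=0}=2\Gamma(\phi,b)(x)-2\Gamma(\phi,\sqrt L\phi)(x)
\le\Bigl(\frac{\sqrt2}{21}-\frac1{8\sqrt\pi}\Bigr)\sqrt{j(x)}<0 ,
\]
because $128\pi<21^2$. So again $\Gamma\psi_s(x)<1$ for small $s>0$.

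We may therefore insert $\psi_s$ in~\eqref{eq:VI}. Dividing by $s$ and letting $s\to0$, we obtain
\[
\ip ub\le\ip u{\sqrt L\phi}=X .
\]
Now take $b=\frac1{21}\sgn u$ on an arbitrary finite subset of $A$, and $b=0$ elsewhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BEweak}]
Replacing $\omega$ by $\omega/\tau$, we may assume $\tau=1$. If $x\in A$ and $|g(x)|>1$, then $|u(x)|>\frac12$ or $|\sqrt L\phi(x)|>\frac12$. By~\eqref{eq:bad}, Lemma~\ref{lem:overflow} and~\eqref{eq:XYBE},
\[
m\{|g|>1\}\le m(V\setminus A)+2\sum_{y\in A}m(y)|u(y)|+4Y\le16Y+42X+4Y\le42\|\omega\|_1 .\qedhere
\]
\end{proof}

\subsection{Ollivier curvature}

In this section $\Qmin>0$ and $G$ has non-negative Ollivier curvature at scale $R$. For $R=1$ the first lemma is the well-known Lipschitz contraction; see~\cite{MW}.

\begin{lemma}\label{lem:lipschitz}
For $f\in\ell^2$ and $t\ge0$ we have $\|\nabla_RP_tf\|_\infty\le\|\nabla_Rf\|_\infty$.
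\end{lemma}

\begin{proof}
Let $\varepsilon=1/(2\D)$ and $T=I+\varepsilon\Delta$. Since $P_t$ is a Poisson average of the powers of $T$, it suffices to show that $\|\nabla_Rf\|_\infty\le1$ implies $\|\nabla_RTf\|_\infty\le1$. The assumption means that $f$ is $1$-Lipschitz for the metric $\rho=\lceil d/R\rceil$.

Fix $x,y$ with $\rho(x,y)=1$, and write $f(y)-f(x)=1-\theta$ with $\theta\ge0$. The function
\[
h(z)=\max\{f(z),\,f(x)+1-\rho(y,z)\}
\]
is $1$-Lipschitz for $\rho$ and satisfies $h(y)-h(x)=1$. Thus $\Delta h(y)\le\Delta h(x)$. Also $0\le h-f\le\theta$, which gives $|\Delta h-\Delta f|\le\D\theta$. Therefore
\[
Tf(y)-Tf(x)\le1-\theta+2\varepsilon\D\theta=1 .\qedhere
\]
\end{proof}

Next we compare the $R$-gradient with the energy. This is a summed variant of a pointwise estimate in~\cite{KLM}.

\begin{lemma}\label{lem:compare}
For every function $f$ we have $\sum_xm(x)|\nabla_Rf|(x)^2\le M\|\Gamma f\|_1$.
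\end{lemma}

\begin{proof}
For $z\sim z'$ we have $(f(z')-f(z))^2\le2\Gamma f(z)/\Qmin$. The Cauchy--Schwarz inequality along a shortest path gives
\[
|\nabla_Rf|(x)^2\le\frac{2R}{\Qmin}\sum_{z\in B_{R-1}(x)}\Gamma f(z).
\]
Since $m(z')\le w(z,z')/\Qmin$, the neighbors of a vertex $z$ have total measure at most $m(z)\D/\Qmin$. Hence $m(B_{R-1}(z))\le R(\D/\Qmin)^{R-1}m(z)$. Multiply the displayed inequality by $m(x)$ and sum over $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Ollweak}]
Let $\lambda=\tau\sqrt M$ and $\cC=\{\psi\in\ell^2:\|\nabla_R\psi\|_\infty\le\lambda\}$. By Lemma~\ref{lem:lipschitz} we can apply Lemma~\ref{lem:decomposition} to $\cC$. As $|\nabla\phi(x,y)|\le\lambda$ on every edge, \eqref{eq:XY} gives $Y\le\lambda\|\omega\|_{1,E}$.

Let $S=\{x:|\nabla_R\phi|(x)=\lambda\}$. If $x\notin S$, then $\phi\pm s1_{\{x\}}\in\cC$ for small $s$, and~\eqref{eq:VI} forces $u(x)=0$. Hence $g=\sqrt L\phi$ outside $S$. By Lemma~\ref{lem:compare} and~\eqref{eq:energy} we have $m(S)\le MY/\lambda^2=Y/\tau^2$. It follows that
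\[
m\{|g|>\tau\}\le m(S)+\frac Y{\tau^2}\le\frac{2Y}{\tau^2}\le\frac{2\sqrt M}\tau\|\omega\|_{1,E}.\qedhere
\]
\end{proof}

\subsection{Interpolation and duality}\label{sec:interpolation}

The rest of the argument is the same for both curvature notions. Here $\|\omega\|_{(p)}$ stands for $\|\omega\|_p$ in the Bakry--\'Emery case and for $\|\omega\|_{p,E}$ in the Ollivier case. Accordingly we set $a=42$ or $a=2\sqrt M$. We include the Marcinkiewicz argument in order to track the constants.

\begin{lemma}\label{lem:interpolation}
For $1<p\le2$, $\delta>0$ and every finitely supported vector field $\omega$,
\[
\|(\delta-\Delta)^{-1/2}\nabla^*\omega\|_p\le\frac3{p-1}\,a^{\frac2p-1}\|\omega\|_{(p)} .
\]
\end{lemma}

\begin{proof}
The map $\omega\mapsto g=(\delta-\Delta)^{-1/2}\nabla^*\omega$ is a contraction for $p=2$, by~\eqref{eq:energy} and duality. Let $p<2$ and $\tau>0$. Split $\omega=\omega_1+\omega_2$, where $\omega_1$ is the part of $\omega$ of size greater than $a\tau$. Size means $|\omega|(x)$ in the first case and $|\omega(x,y)|$ in the second. Let $g_1,g_2$ be the images of $\omega_1,\omega_2$. By Theorem~\ref{thm:BEweak} or Theorem~\ref{thm:Ollweak},
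\[
\|\min(|g_1|,\tau)\|_2^2=\int_0^\tau2s\,m\{|g_1|>s\}\,ds\le2a\tau\|\omega_1\|_{(1)} .
\]
Since $\min(|g|,\tau)\le\min(|g_1|,\tau)+|g_2|$, we get
\[
\|\min(|g|,\tau)\|_2^2\le4a\tau\|\omega_1\|_{(1)}+2\|\omega_2\|_{(2)}^2 .
\]
Multiplying by $\tau^{p-3}$ and integrating over $\tau>0$ yields
\[
\frac2{p(2-p)}\|g\|_p^p\le\Bigl(\frac4{p-1}+\frac2{2-p}\Bigr)a^{2-p}\|\omega\|_{(p)}^p .
\]
That is, $\|g\|_p^p\le\frac{p(3-p)}{p-1}a^{2-p}\|\omega\|_{(p)}^p$. The claim follows because $p(3-p)\le3$ and $3/(p-1)\ge1$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:BE} and~\ref{thm:Oll}]
Let $p\ge2$, and let $p'$ be the conjugate exponent, so that $1/(p'-1)=p-1$. For finitely supported $\omega$, Lemma~\ref{lem:interpolation} gives
\[
\ip{\nabla f}\omega=\ip{\sqrt{\delta-\Delta}\,f}{(\delta-\Delta)^{-1/2}\nabla^*\omega}
\le3(p-1)\,a^{1-\frac2p}\,\|\sqrt{\delta-\Delta}\,f\|_p\,\|\omega\|_{(p')} .
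\]
By~\eqref{eq:root}, we have $\|\sqrt{\delta-\Delta}f-\sqrt{-\Delta}f\|_p\le\sqrt\delta\,\|f\|_p$. Taking the supremum over $\omega$ and letting $\delta\to0$, we conclude that
\[
\|\nabla f\|_{(p)}\le3(p-1)\,a^{1-\frac2p}\,\|\sqrt{-\Delta}f\|_p .
\]
This proves part (i) of both theorems, since $42^{1-2/p}\le42$ and $(2\sqrt M)^{1-2/p}\le2M^{1/2-1/p}$.

For the other parts take $\omega=\nabla f$. As $\delta\to0$, the spectral theorem shows that
\[
(\delta-\Delta)^{-1/2}\nabla^*\nabla f=(\delta-\Delta)^{-1/2}(-\Delta)f\longrightarrow\sqrt{-\Delta}f
\]
in $\ell^2$, and hence pointwise. By Fatou's lemma, part (ii) follows from Lemma~\ref{lem:interpolation}, and part (iii) follows from Theorems~\ref{thm:BEweak} and~\ref{thm:Ollweak}.
\end{proof}

\end{document}
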